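\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\agr}{agr}

\title{Common neighbors of flats and the soundness of the plane-versus-plane test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the plane-versus-plane low-degree test of Raz and Safra has soundness $O(d/q)$. If a table of degree-$d$ polynomials on the planes of $\Fq^m$ passes the test with probability $\varepsilon$, then a single polynomial agrees with the table on an $\varepsilon-O(d/q)$ fraction of the planes. The implied constant is absolute, and a construction shows that the dependence on $q$ is optimal. The same bound holds for flats of every dimension at least two, which improves the dependence on $d$ in the Minzer--Zheng analysis of the cube-versus-cube test. The main step is a count of the common neighbors of three flats. As an application, the plane-versus-point test has error $O(\sqrt{d/q})$ in every dimension.
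\end{abstract}

\section{Introduction}

This paper determines the power of $q$ in the soundness of the plane-versus-plane test, one of the basic low-degree tests behind probabilistically checkable proofs with small error.

Let $q$ be a prime power, and let $2\le k<m$ and $1\le d<q$ be integers. The notations $X\ll Y$ and $X=O(Y)$ mean that $|X|\le CY$ for an absolute constant $C$. In particular, implied constants never depend on $k,m,d$ or $q$.

A \emph{table} $T$ assigns to each affine $k$-flat $s\subset\Fq^m$ a polynomial $T[s]$ on $s$ of degree at most $d$. The \emph{$k$-flat test} chooses a uniformly random $(k-1)$-flat $\ell$ and a uniformly random pair of distinct $k$-flats $s,s'$ containing $\ell$. It accepts if $T[s]|_\ell=T[s']|_\ell$. The cases $k=2$ and $k=3$ are the \emph{plane-versus-plane} and \emph{cube-versus-cube} tests. Write $\acc(T)$ for the acceptance probability, and put
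\[
 \agr(T)=\max_g\ \Pr_s\bigl[T[s]=g|_s\bigr],
\]
where $g$ ranges over the polynomials on $\Fq^m$ of degree at most $d$. The soundness problem asks how large $\acc(T)$ must be in order to force $\agr(T)\gg\acc(T)$.

Raz and Safra \cite{RS} introduced the plane test, and showed that it detects a global polynomial once $\acc(T)\ge\mathrm{poly}(m,d)\,q^{-c}$ for some $c>0$. The explicit analysis of Moshkovitz and Raz \cite{MR} has $c=1/8$. For the related test that compares a line with a point, bounds with small exponents are due to Arora and Sudan \cite{AS} and to Harsha, Kumar, Saptharishi, and Sudan \cite{HKSS}.

Better exponents were obtained by replacing planes with cubes. Bhangale, Dinur, and Livni Navon \cite{BDL} reached the threshold $\mathrm{poly}(d)\,q^{-1/2}$ for $k=3$, and Minzer and Zheng \cite{MZ} then found the correct power of $q$.

\begin{theorem}[Minzer--Zheng]\label{thm:MZ}
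Let $k=3$. If $\acc(T)\ge Cd^{C}/q$, where $C$ is a sufficiently large absolute constant, then $\agr(T)\gg\acc(T)$.
\end{theorem}

These works leave open whether the original plane test also has soundness $\mathrm{poly}(d)/q$. To our knowledge this was not known even for $m=3$, where the argument of Raz and Safra stops at $\sqrt{d/q}$.

We begin with two consequences of our main theorem. The first answers this question, with linear dependence on $d$.

\begin{corollary}[Plane versus plane]\label{cor:planes}
For every table $T$ on the planes of $\Fq^m$,
\[
 \agr(T)\ge\acc(T)-O(d/q).
\]
\end{corollary}

The second concerns the form of the test that is analyzed in \cite{MR}.

\begin{corollary}[Plane versus point]\label{cor:points}
Let $T$ be a table on the planes of $\Fq^m$, and let $f\colon\Fq^m\to\Fq$. Put $\gamma=\Pr[T[s](x)=f(x)]$, where $s$ is a uniform plane and $x$ is a uniform point of $s$. Then some polynomial $g$ of degree at most $d$ satisfies
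\[
 \Pr_x[g(x)=f(x)]\ge\gamma-O\bigl(\sqrt{d/q}\bigr).
\]
\end{corollary}

The general result applies to every $k\ge2$. It also shows that a short list of polynomials accounts for all but $O(d/q)$ of the acceptance probability.

\begin{theorem}[Main theorem]\label{thm:main}
Let $2\le k<m$ and $1\le d<q$, and let $T$ be a table on the $k$-flats of $\Fq^m$. Then
\begin{equation}\label{eq:main}
 \agr(T)\ge\acc(T)-O(d/q).
\end{equation}
Moreover, there are polynomials $g_1,\dots,g_t$ of degree at most $d$, with $0\le t\le q/d$, such that
\begin{equation}\label{eq:list}
 \Pr\bigl[\text{the test accepts, and no $g_i$ agrees with both $T[s]$ and $T[s']$}\bigr]\ll d/q.
\end{equation}
\end{theorem}

Corollary~\ref{cor:planes} is the case $k=2$. The case $k=3$ lowers the threshold in Theorem~\ref{thm:MZ} to $O(d/q)$.

For $m\ge k+2$, Proposition~\ref{prop:lower} gives tables with $\acc(T)\ge(1-o(1))/q$ and $\agr(T)\ll q^{-2}$. Thus the power of $q$ in Theorem~\ref{thm:main} is optimal, and for bounded $d$ the error term is optimal up to a constant factor. We do not know whether the factor $d$ is needed.

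\subsection{Proof ideas and outline}

Our starting point is the approach of Lund and Zhang \cite{LZ} to point--flat incidences. They bound the number of pairs of flats with a prescribed intersection by taking a moment of the degrees in the intersection graph. The moment is sorted by the relative position of the flats involved, and the common neighbors are counted in each position. This bounds the intersection counts in terms of one another. For $d=1$, the graphs of the polynomials $T[s]$ are $k$-flats in $\Fq^{m+1}$, and $\acc(T)$ is essentially one of their pair counts. We adapt this method, but use none of the theorems of \cite{LZ}.

Suppose that $m=3$ and $\acc(T)=\varepsilon$, and join two planes when their polynomials agree on their common line. Two planes that are not joined have $O(dq^2)$ common neighbors. This observation of Raz and Safra controls the second moment of the degrees, and it gives many triangles only when $\varepsilon^2\gg d/q$.

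We use the third moment. Three planes, no two of them joined, have at most $d^3$ common neighbors in general position with them. There are about $q^9$ triples, while the third moment is at least about $\varepsilon^3q^{12}$. So once $\varepsilon$ exceeds a large multiple of $d/q$, the moment must be dominated by triples containing a joined pair. Some neighborhood then has constant edge density, and inside it the second moment suffices to find a large clique.

We apply this count twice. The first application gives each $(k+1)$-flat a list of polynomials. Fixing the value at one point typically selects a single member of each list, and the second application joins these members into polynomials on $(k+2)$-flats. After that, the classical line test applies with success probability close to one. The devices of fixing a point and a value, passing to a test with high success probability, and merging the resulting polynomials by expansion come from \cite{BDL,MZ}.

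\subsection{Organization}

Section~\ref{sec:lower} contains the lower-bound construction, and Section~\ref{sec:app} deduces Corollary~\ref{cor:points}. Section~\ref{sec:graph} records two sampling estimates. Section~\ref{sec:hyper} contains the common-neighbor count and its consequences for families of hyperplanes. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Throughout, $\theta_j=(q^{j+1}-1)/(q-1)$, so $q^j\le\theta_j\le2q^j$.

\section{Lower bounds}\label{sec:lower}

The barrier at $1/q$ is known for cubes; see \cite{BDL,MZ}. We give a version for all $k$, in which the flats contained in a common hyperplane receive consistent polynomials.

\begin{proposition}[Contained-flat construction]\label{prop:lower}
Suppose that $m\ge k+2$ and $q\ge5$. There is a table $T$ with
\[
 \acc(T)\ge q^{-1}-O(q^{-2}),\qquad \agr(T)\ll q^{-2}.
\]
\end{proposition}

\begin{proof}
The space $\Fq^{k+1}$ has $q\theta_k\le2q^{k+1}$ affine hyperplanes. Give each hyperplane $h$ an independent uniform polynomial $T_0[h]$ of degree at most $d$. Put $D=\binom{d+k}{k}$ and $t=4q^{k-1}$. There are $q^D$ polynomials on each hyperplane, and $q^{D(d+k+1)/(k+1)}$ on $\Fq^{k+1}$. Hence the probability that some polynomial agrees with $T_0$ on $t$ hyperplanes is at most
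\[
 q^{E}\,\frac{2^t}{t!},\qquad E=\frac{D(d+k+1)}{k+1}-t(D-k-1).
\]
If $d=1$, then $E=k+2$. If $d\ge2$, then $D\ge2(k+1)$, so $E\le D(d+1)-tD/2\le0$. In both cases the probability is at most $t^42^t/t!<1$. We may therefore fix $T_0$ with $\agr(T_0)\le4q^{-2}$.

Let $\pi\colon\Fq^m\to\Fq^{k+1}$ be a linear surjection. Call a $k$-flat \emph{regular} if $\pi$ is injective on it. All but an $O(q^{-2})$ fraction of the $k$-flats are regular. Put $T[s]=T_0[\pi(s)]\circ\pi$ for regular $s$, and $T[s]=0$ otherwise.

Let $s$ be regular and let $\ell\subset s$ be a $(k-1)$-flat. Exactly $q^{m-k-1}$ of the $\theta_{m-k}$ flats $s'\supset\ell$ satisfy $\pi(s')=\pi(s)$, and all of them are consistent with $s$ on $\ell$. Since $m-k\ge2$, this gives the bound on $\acc(T)$.

A uniform regular flat can be written as $\iota(h)$, where $h$ is a uniform hyperplane and $\iota$ is an independent uniform affine right inverse of $\pi$. If $g$ agrees with $T[\iota(h)]$, then $g\circ\iota$ agrees with $T_0[h]$. For each $\iota$, this has probability at most $4q^{-2}$. Thus $\agr(T)\ll q^{-2}$.
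\end{proof}

\section{Application to the plane-versus-point test}\label{sec:app}

The passage from \eqref{eq:list} to a statement about points follows standard lines; compare \cite{RS,MR}.

\begin{proof}[Proof of Corollary~\ref{cor:points}]
Take $g_1,\dots,g_t$ from Theorem~\ref{thm:main}. Let $B_i$ be the set of planes $s$ for which $i$ is the least index with $T[s]=g_i|_s$. Let $\beta_i$ be its density, and let $B_0$ be the set of remaining planes. Write $\gamma=\sum_{i\ge0}\gamma_i$, where $\gamma_i$ is the contribution of $B_i$.

Choose a uniform incident point--line pair $(x,\ell)$ and two independent planes $s,s'\supset\ell$. By Cauchy--Schwarz,
\[
 \gamma_0^2\le\Pr\bigl[s,s'\in B_0\text{ and }T[s](x)=T[s'](x)\bigr].
\]
The case $s=s'$ contributes at most $1/q$. Distinct planes that are consistent on $\ell$ contribute $O(d/q)$, by \eqref{eq:list}. The other pairs contribute at most $d/q$, since distinct polynomials on $\ell$ agree at no more than $d$ points. Hence $\gamma_0\ll\sqrt{d/q}$.

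For $i\ge1$, let $y_i$ be the density of $\{x:g_i(x)=f(x)\}$. Two distinct points of a uniform plane form a uniform pair of distinct points. So the density of this set on a uniform plane has mean $y_i$ and variance at most $q^{-2}$. It follows that $\gamma_i\le\beta_iy_i+\beta_i^{1/2}/q$, and therefore
\[
 \sum_{i\ge1}\gamma_i\le\max_iy_i+\frac{t^{1/2}}q\le\max_iy_i+q^{-1/2}.\qedhere
\]
\end{proof}

\section{Two graph-theoretic lemmas}\label{sec:graph}

From now on, flats are projective unless stated otherwise. Write $u_+=\max\{u,0\}$. The first lemma is the usual codegree estimate for the point--line incidence graph.

\begin{lemma}\label{lem:sample}
Let $X$ be a set of points of density $p$ in $\PG(r,q)$, where $r\ge2$. Let $p_L$ be the density of $X$ on a uniform line $L$. Then
\[
 \E\bigl[p_L\,(p/2-p_L)_+\bigr]\le\frac{p}{q+1}.
\]
\end{lemma}

\begin{proof}
Two distinct points of $L$ form a uniform pair of distinct points. Thus $\E p_L=p$ and $\E p_L^2\le p/(q+1)+p^2$. The claim follows because $p_L(p/2-p_L)_+\le(p-p_L)^2$.
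\end{proof}

Two $k$-flats of $\PG(m,q)$ are \emph{adjacent} if they meet in a $(k-1)$-flat.

\begin{lemma}\label{lem:expand}
Let $B$ be a set of $k$-flats of density $\beta$. If $(s,s')$ is a uniform ordered pair of adjacent $k$-flats, then
\[
 \Pr[s,s'\in B]\le\beta^2+\beta/q.
\]
\end{lemma}

\begin{proof}
Write $[a]=(q^a-1)/(q-1)$. The eigenvalues of the Grassmann graph are
\[
 q^{j+1}[k+1-j][m-k-j]-[j],\qquad 0\le j\le\min\{k+1,m-k\},
\]
and $j=0$ gives the degree \cite[Theorem~9.3.3]{BCN}. Since $[a-j]\le q^{-j}[a]$, every other eigenvalue is at most $1/q$ times the degree. Now expand the indicator function of $B$ in an orthonormal eigenbasis.
\end{proof}

\section{Bounds for agreeing hyperplanes}\label{sec:hyper}

We identify each flat with its underlying vector space. A \emph{form} on a flat is a homogeneous polynomial of degree $d$ on that space, possibly zero. Two forms \emph{agree on} a subflat if their restrictions to it are equal. We use two elementary facts.

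\begin{itemize}
\item[(F1)] Distinct forms on a flat agree on at most $d$ of its hyperplanes, since each such hyperplane gives a linear factor of their difference.
\item[(F2)] Distinct forms on a flat agree on at most a $d/q$ fraction of its points, by the Schwartz--Zippel lemma.
\end{itemize}

Throughout this section, $U$ is a flat of dimension at least three, $N\ge q^3$, and $\cH$ is a set of at most $N$ hyperplanes of $U$. Each $H\in\cH$ carries a form $F_H$. In the \emph{agreement graph}, distinct $H,H'\in\cH$ are joined if $F_H$ and $F_{H'}$ agree on $H\cap H'$. A form $G$ on $U$ \emph{explains} $H$ if $G|_H=F_H$. Hyperplanes are \emph{independent} if their defining linear functionals are linearly independent.

\begin{lemma}[Common neighbors]\label{lem:kernel}
\leavevmode
\begin{enumerate}
\item[(a)] Two distinct hyperplanes that are not joined have at most $2dq^2$ common neighbors.
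\item[(b)] If no two of $H_1,H_2,H_3$ are joined, then they have at most $d^3$ common neighbors $H$ for which $H,H_1,H_2,H_3$ are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a common neighbor of two distinct hyperplanes $H_i,H_j$ that are not joined. Both $F_{H_i}$ and $F_{H_j}$ agree with $F_H$ on $H\cap H_i\cap H_j$. This flat is therefore a proper subflat of $H_i\cap H_j$, and hence a hyperplane of it. By (F1), it has at most $d$ possible values.

Each such value has codimension three in $U$, and so lies in $\theta_2\le2q^2$ hyperplanes. This proves (a).

For (b), extend the functionals defining $H,H_1,H_2,H_3$ to a system of coordinates. In these coordinates one sees that the three flats $H\cap H_i\cap H_j$, $i<j$, span $H$. There are at most $d^3$ choices for them.
\end{proof}

\begin{proposition}[The third-moment step]\label{prop:third}
If the agreement graph has average degree $\Delta\ge6000\,dN/q$, then some form on $U$ explains at least $\Delta/50$ members of $\cH$.
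\end{proposition}

\begin{proof}
Put $R=dN/q$. Since $N\ge q^3$, we have
\[
 R\ge dq^2,\qquad R^3\ge d^3N^2.
\]
A graph of average degree $\Delta$ has an induced subgraph of minimum degree at least $\Delta/2$. Pass to such a subgraph, and let $n\le N$ be its order.

\medskip
\noindent\emph{A dense neighborhood.}
Let $D_H$ be the degree of $H$, and let $t_H$ be the number of ordered joined pairs in its neighborhood. The sum $\sum_HD_H^3$ counts the tuples $(H,H_1,H_2,H_3)$ in which each $H_i$ is a neighbor of $H$. We sort them into three types.

If the four hyperplanes are dependent, then either $H_2$ contains $H\cap H_1$, or $H\cap H_1\cap H_2$ has codimension three and $H_3$ contains it. For each $H$, this gives at most $(q+\theta_2)D_H^2\le3q^2D_H^2$ tuples. If they are independent and no two of $H_1,H_2,H_3$ are joined, Lemma~\ref{lem:kernel}(b) gives at most $d^3n^3\le nR^3$ tuples in total. In every remaining tuple, two of $H_1,H_2,H_3$ are joined. Thus
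\begin{equation}\label{eq:third}
 \sum_HD_H^3\le3q^2\sum_HD_H^2+nR^3+3\sum_HD_Ht_H.
\end{equation}
Since $D_H\ge3000R$, each of the first two terms on the right is at most a quarter of the left side. Consequently some $H$ has $t_H\ge D_H^2/6$. Fix this $H$, and put $D=D_H\ge\Delta/2$.

\medskip
\noindent\emph{A large clique.}
This part and the next follow Raz and Safra \cite{RS}. The neighborhood of $H$ contains an induced subgraph $\Gamma$ with at most $D$ vertices and minimum degree at least $D/12$. By Lemma~\ref{lem:kernel}(a), there are at most $2R|\Gamma|^2$ ordered paths of length two in $\Gamma$ whose ends are distinct and not joined. Hence some vertex of $\Gamma$ has a neighborhood $M$ in $\Gamma$ containing at most $2RD$ ordered pairs that are distinct and not joined. Note that
\[
 |M|\ge D/12\ge\Delta/24\ge250R.
\]
Discard each member of $M$ that fails to be joined to more than $|M|/5$ other members. At most $10RD/|M|\le120R\le|M|/2$ members are discarded. Any two of the remaining members have at least $3|M|/5-2>2R$ common neighbors, so they are joined, by Lemma~\ref{lem:kernel}(a). We obtain a clique $\cK$ with $|\cK|\ge\Delta/48\ge125R$.

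\medskip
\noindent\emph{Interpolation.}
A \emph{pencil} is the set of the $q+1$ hyperplanes containing a given flat of codimension two. The pencils through pairs from a set of at most $d+1$ hyperplanes cover at most $\binom{d+1}2(q+1)\le R$ hyperplanes. We can therefore choose distinct $H_0,\dots,H_d\in\cK$ greedily, with no three in a pencil. Let $h_i$ be a functional defining $H_i$.

Let $G_0$ be any extension of $F_{H_0}$ to $U$. Suppose that $1\le j\le d$ and that $G_{j-1}$ explains $H_0,\dots,H_{j-1}$. The form $F_{H_j}-G_{j-1}|_{H_j}$ vanishes on the $j$ distinct hyperplanes $H_i\cap H_j$, $i<j$, of $H_j$. It is thus the restriction of $h_0\cdots h_{j-1}Q$ for some homogeneous polynomial $Q$ of degree $d-j$ on $U$. The form $G_j=G_{j-1}+h_0\cdots h_{j-1}Q$ explains $H_0,\dots,H_j$.

If $H'\in\cK$ lies in no pencil through two of the $H_i$, then $F_{H'}$ and $G_d$ agree on $d+1$ distinct hyperplanes of $H'$. By (F1), $G_d$ explains $H'$. So $G_d$ explains at least $|\cK|-R\ge\Delta/50$ members.
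\end{proof}

\begin{corollary}[Decomposition into classes]\label{cor:classes}
Let $\lambda\ge120\,d/q$. There are distinct forms $G_1,\dots,G_t$ on $U$ and disjoint classes $\cH_1,\dots,\cH_t\subseteq\cH$ with the following properties.
\begin{enumerate}
\item[(a)] The form $G_i$ explains every member of $\cH_i$.
\item[(b)] We have $t\le|\cH|/(\lambda N)\le1/\lambda$.
\item[(c)] At most $51\lambda N|\cH|$ ordered joined pairs fail to lie in a common class.
\end{enumerate}
\end{corollary}

\begin{proof}
As long as some form explains at least $\lambda N$ of the remaining hyperplanes, remove all the remaining hyperplanes that it explains, and let them be the next class. This gives distinct forms satisfying (a) and (b). By Proposition~\ref{prop:third}, the hyperplanes left at the end span fewer than $50\lambda N|\cH|$ ordered joined pairs, or none at all.

Every other pair counted in (c) consists, in some order, of a hyperplane $H\in\cH_i$ and a hyperplane $H'$ that survives step $i$. Then $G_i$ does not explain $H'$, but it agrees with $F_{H'}$ on $H\cap H'$. Given $i$ and $H'$, (F1) leaves at most $dq$ choices for $H$. The number of these pairs is at most $2dq|\cH|/\lambda\le q^2|\cH|\le\lambda N|\cH|$.
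\end{proof}

\section{From local to global agreement}\label{sec:main}

We need the line test in the range where it almost always accepts. Distances between functions are relative Hamming distances. For $f\colon\Fq^n\to\Fq$, let $\delta(f)$ be the expected distance from $t\mapsto f(v+th)$ to the nearest univariate polynomial of degree at most $d$, where $v,h\in\Fq^n$ are independent and uniform.

\begin{theorem}[Friedl--Sudan \cite{FS}]\label{thm:FS}
There is an absolute constant $C_1$ such that, if $q\ge C_1d$, then every $f\colon\Fq^n\to\Fq$ is within distance $C_1\delta(f)$ of a polynomial of degree at most $d$.
\end{theorem}

The statement in \cite{FS} gives distance at most $2\delta(f)$ when $\delta(f)$ is below an absolute constant, which implies the version above.

A \emph{partial table} $T$ on $\PG(m,q)$ consists of a set $\cA$ of $k$-flats and a form $T[s]$ on each $s\in\cA$. Write $s\sim s'$ if $s,s'\in\cA$ are adjacent and their forms agree on $s\cap s'$. Let $\acc(T)$ be the fraction of all ordered adjacent pairs with $s\sim s'$. Let $\agr(T)$ be the maximum, over forms $g$ on $\PG(m,q)$, of the fraction of all $k$-flats $s$ that satisfy $s\in\cA$ and $T[s]=g|_s$.

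\begin{proposition}\label{prop:global}
There are absolute constants $C_0,c>0$ such that every partial table with $\acc(T)\ge C_0d/q$ satisfies $\agr(T)\ge c\acc(T)$.
\end{proposition}

The proof occupies the next four subsections. Let $\eta\le1/10$ be a small absolute constant, to be fixed in Section~\ref{sec:merge}; until then, implied constants do not depend on $\eta$. Put
\[
 C_0=\eta^{-2}\max\{120,C_1\},\qquad \varepsilon=\acc(T),\qquad \lambda=\eta\varepsilon,\qquad\lambda'=\eta^2\varepsilon,\qquad N=\theta_{k+1}.
\]
Then $N\ge q^3$, $q\ge C_1d$, and
\begin{equation}\label{eq:params}
 \lambda\ge\lambda'\ge\frac{120d}{q},\qquad \frac dq\le\frac d{q\varepsilon}\le\frac d{q\lambda}\le\eta.
\end{equation}

If $m=k+1$, the agreement graph on $\cA$ has average degree at least $\varepsilon(N-1)\ge6000\,dN/q$, and Proposition~\ref{prop:third} gives $\agr(T)\ge\varepsilon/100$. We assume from now on that $m\ge k+2$.

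Let $a(s)$ be the fraction of the flats $s'$ adjacent to $s$ for which $s\sim s'$. Repeatedly delete from $\cA$ a flat whose current value of $a(s)$ is less than $\varepsilon/2$. The deletions lower the acceptance probability by less than $\varepsilon$ in total, so they cannot exhaust $\cA$. Keeping the value of $\varepsilon$, we may thus assume that
\begin{equation}\label{eq:mindeg}
 a(s)\ge\varepsilon/2\qquad(s\in\cA).
\end{equation}
Let $\mu>0$ be the density of $\cA$.

The letters $x,\ell,s,C,W$ will denote flats of dimensions $0,k-1,k,k+1,k+2$. Unless stated otherwise, probabilities refer to a uniform flag $x\in s\subset C\subset W$ conditioned on $s\in\cA$. Expectations marked with a subscript $0$ refer to unconditioned uniform flags.

\subsection{Forms on \texorpdfstring{$(k+1)$}{(k+1)}-flats}

For each $C$, let $\cA_C$ be the set of members of $\cA$ contained in $C$. Apply Corollary~\ref{cor:classes} to $\cA_C$ with parameter $\lambda$, and let $L(C)$ be the resulting set of forms on $C$. Then
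\begin{equation}\label{eq:listsize}
 |L(C)|\le\frac{|\cA_C|}{\lambda N}\le\frac1\lambda,\qquad \E_0|L(C)|\le\frac\mu\lambda.
\end{equation}
If $s$ belongs to one of the classes in $C$, let $g_{s,C}\in L(C)$ be the form of that class. Thus $g_{s,C}|_s=T[s]$. Call $(x,s,C)$ \emph{clean} if $g_{s,C}$ is defined and no other member of $L(C)$ agrees with it on $x$.

\begin{lemma}\label{lem:clean}
The triple $(x,s,C)$ is clean with probability $1-O(\eta)$.
\end{lemma}

\begin{proof}
Let $a_C(s)$ be the fraction of the other $N-1$ hyperplanes $s'$ of $C$ for which $s\sim s'$. We first show that $a_C(s)$ is rarely small.

For a form $\tau$ on $\ell$, let $p(\ell,\tau)$ be the fraction of the $k$-flats $s\supset\ell$ with $s\in\cA$ and $T[s]|_\ell=\tau$. Let $p_C(\ell,\tau)$ be the corresponding fraction among those inside $C$. The $k$-flats and $(k+1)$-flats through $\ell$ are the points and lines of a $\PG(m-k,q)$. Hence Lemma~\ref{lem:sample} gives
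\[ \E_0\sum_\tau p_C(\ell,\tau)\Bigl(\tfrac12p(\ell,\tau)-p_C(\ell,\tau)\Bigr)_+
 \le\frac1{q+1}\E_0\sum_\tau p(\ell,\tau)=\frac{\mu}{q+1}.
\]
The left side equals $\mu$ times the expectation of $(p/2-p_C)_+$ at $(\ell,T[s]|_\ell)$, where $\ell$ is a uniform hyperplane of $s$. For fixed $s$ and $C$, the average of $p$ over $\ell$ is at least $a(s)$, and that of $p_C$ is at most $a_C(s)+1/q$. By convexity,
\[
 \E\Bigl(\tfrac12a(s)-a_C(s)-\tfrac1q\Bigr)_+\le\frac1q.
\]
In view of \eqref{eq:mindeg} and $1/q\le\varepsilon/16$, this gives
\[
 \Pr[a_C(s)<\varepsilon/16]\le\frac8{q\varepsilon}\ll\eta.
\]

If $g_{s,C}$ is undefined, no joined pair containing $s$ lies in a class of $C$. Summing Corollary~\ref{cor:classes}(c) over $C$, we get
\[
 \E\bigl[a_C(s)\,\mathbf 1\{g_{s,C}\text{ is undefined}\}\bigr]\le102\lambda.
\]
The last two estimates show that $g_{s,C}$ is undefined with probability $O(\eta+\lambda/\varepsilon)=O(\eta)$.

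It remains to bound collisions. By (F1), \eqref{eq:params} and \eqref{eq:listsize}, the number of hyperplanes of $C$ on which two members of $L(C)$ agree is at most
\[
 d|L(C)|^2\le\frac{d|\cA_C|}{\lambda^2N}\le\eta|\cA_C|.
\]
For any other $s$ with $g_{s,C}$ defined, (F2) shows that a uniform $x\in s$ gives a collision with probability at most $|L(C)|d/q\le\eta$.
\end{proof}

\subsection{Forms on \texorpdfstring{$(k+2)$}{(k+2)}-flats}

Fix a point $x\in W$ and a form $\sigma$ on $x$. Let $\cH(x,W,\sigma)$ be the set of flats $C$ with $x\in C\subset W$ such that exactly one member of $L(C)$ restricts to $\sigma$ on $x$. Let $F_C$ be that member. There are $N$ hyperplanes of $W$ through $x$, so we may apply Corollary~\ref{cor:classes} to $\cH(x,W,\sigma)$, this time with parameter $\lambda'$.

If $(x,s,C)$ is clean and $\sigma=T[s]|_x$, then $C\in\cH(x,W,\sigma)$ and $F_C=g_{s,C}$. If in addition $C$ belongs to one of the classes, let $G(x,s,C,W)$ be the form of that class. In all other cases $G(x,s,C,W)$ is undefined, and any equation involving it is regarded as false. When it is defined,
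\begin{equation}\label{eq:G}
 G(x,s,C,W)|_C=g_{s,C},\quad\text{and $G(x,s,C,W)$ depends on $s$ only through $T[s]|_x$.}
\end{equation}

\begin{lemma}\label{lem:pencil}
There are forms $G_{x,s,W}$ on $W$ such that
\[
 \Pr\bigl[G(x,s,C,W)=G_{x,s,W}\bigr]=1-O(\eta).
\]
\end{lemma}

\begin{proof}
Given $(x,s,W)$, choose a uniform pair of distinct flats $C,C'$ between $s$ and $W$. By Lemma~\ref{lem:clean}, both $(x,s,C)$ and $(x,s,C')$ are clean with probability $1-O(\eta)$. In that case $C$ and $C'$ are joined in $\cH(x,W,T[s]|_x)$, since both their forms restrict to $T[s]$ on $C\cap C'=s$. Call the outcome \emph{bad} if both triples are clean but $C$ and $C'$ do not lie in a common class.

Fix $(x,W)$ and drop the conditioning on $s\in\cA$. The outcomes $(s,C,C')$ then correspond to the $N(N-1)$ ordered pairs of distinct hyperplanes of $W$ through $x$. By Corollary~\ref{cor:classes}(c), the number of bad outcomes is at most
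\[
 51\lambda'N\sum_\sigma|\cH(x,W,\sigma)|\le51\lambda'N\sum_{x\in C\subset W}|L(C)|.
\]
Average over $(x,W)$ and use \eqref{eq:listsize}. The unconditioned probability of a bad outcome is at most $102\lambda'\mu/\lambda=102\eta\mu$, so its conditioned probability is $O(\eta)$.

Thus $G(x,s,C,W)=G(x,s,C',W)$ with probability $1-O(\eta)$. For each $(x,s,W)$, take $G_{x,s,W}$ to be a most frequent value of $G(x,s,\cdot,W)$, or zero if there is none.
\end{proof}

\subsection{A global form for each flat}

\begin{lemma}\label{lem:global}
There are forms $g_s$ on $\PG(m,q)$, one for each $s\in\cA$, such that
\[
 \Pr\bigl[G(x,s,C,W)=g_s|_W\bigr]=1-O(\eta).
\]
\end{lemma}

\begin{proof}
Let $V=\Fq^{m+1}$. For $s\in\cA$, define $f_s\colon V\to\Fq$ as follows. If $v\notin s$ and $g_{s,C}$ is defined for $C=s+\langle v\rangle$, put $f_s(v)=g_{s,C}(v)$. Otherwise put $f_s(v)=0$. Let $\tilde g_s$ be a polynomial of degree at most $d$ nearest to $f_s$, and let $g_s$ be its homogeneous part of degree $d$.

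Fix $x\in s$, and let $e(x,s)$ be the probability, over $C$ and $W$, that $G(x,s,C,W)=G_{x,s,W}$ fails. By Lemma~\ref{lem:pencil}, $\E\,e(x,s)\ll\eta$.

Uniform vectors $v,h\in V$ are linearly independent modulo $s$ with probability at least $1-2/q$. Condition on this event and put $W=s+\langle v,h\rangle$. For each $t\in\Fq$, the pair $(s+\langle v+th\rangle,W)$ is a uniform flag above $s$. By \eqref{eq:G}, we have $f_s(v+th)=G_{x,s,W}(v+th)$ except with probability $e(x,s)$. The right side is a polynomial in $t$ of degree at most $d$. Hence $\delta(f_s)\le e(x,s)+2/q$, and Theorem~\ref{thm:FS} shows that $f_s$ and $\tilde g_s$ are at distance $O(e(x,s)+1/q)$.

Now choose a uniform $W\supset s$ and a uniform $v\in W\setminus s$. Then $v$ is uniform in $V\setminus s$, and $(s+\langle v\rangle,W)$ is a uniform flag above $s$. Comparing both polynomials with $f_s$, we find
\[
 \Pr\bigl[\tilde g_s(v)\ne G_{x,s,W}(v)\bigr]\ll e(x,s)+1/q.
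\]
By the Schwartz--Zippel lemma, distinct polynomials of degree at most $d$ on $W$ differ on at least half of $W\setminus s$. Therefore $\tilde g_s|_W=G_{x,s,W}$ for all but an $O(e(x,s)+1/q)$ fraction of the $W\supset s$. For these $W$ we also have $g_s|_W=G_{x,s,W}$, because $G_{x,s,W}$ is homogeneous. Average over $(x,s)$ and apply Lemma~\ref{lem:pencil} again.
\end{proof}

\subsection{Merging the global forms}\label{sec:merge}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Call $(x,s,C)$ \emph{good} if $s\in\cA$ and $G(x,s,C,W)=g_s|_W$ for more than three quarters of the flats $W\supset C$. By Lemma~\ref{lem:global} and Markov's inequality, this has probability $1-O(\eta)$. Fix $\eta$ so that the probability is at least $1/2$. By \eqref{eq:G}, a good triple satisfies $g_s|_s=T[s]$.

Suppose that $(x,s,C)$ and $(x,s',C)$ are good and that $g_{s,C}=g_{s',C}$. Then $T[s]|_x=T[s']|_x$, so \eqref{eq:G} shows that $g_s$ and $g_{s'}$ agree on more than half of the flats $W\supset C$. These flats partition the points outside $C$ into equal parts. Thus $g_s$ and $g_{s'}$ agree on more than a $\frac12(1-1/q)$ fraction of all points, and (F2) gives $g_s=g_{s'}$.

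For each form $g$ on $\PG(m,q)$, let
\[
 B_g=\{s\in\cA:g_s=g\text{ and }g|_s=T[s]\},
\]
and let $\beta_g$ be its density. These sets are disjoint, so $\sum_g\beta_g\le\mu$. Choose an unconditioned uniform flag $x\in C$, and then two independent uniform $k$-flats $s,s'$ between $x$ and $C$. Let $\Pi$ be the probability that $s$ and $s'$ lie in a common set $B_g$.

Let $u(x,C)$ be the fraction of the $k$-flats between $x$ and $C$ that give good triples. Then $\E_0u\ge\mu/2$. These flats fall into at most $|L(C)|$ groups according to the value of $g_{s,C}$, and we have just shown that each group lies in a single $B_g$. Two applications of Cauchy--Schwarz and \eqref{eq:listsize} give
\[
 \Pi\ge\E_0\frac{u(x,C)^2}{|L(C)|}\ge\frac{(\E_0u)^2}{\E_0|L(C)|}\ge\frac{\lambda\mu}4,
\]
where the ratio is taken to be zero when $L(C)$ is empty.

On the other hand, $s=s'$ with probability $1/\theta_k\le1/q$, and otherwise $(s,s')$ is a uniform adjacent pair. By Lemma~\ref{lem:expand},
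\[
 \Pi\le\sum_g\Bigl(\beta_g^2+\frac{2\beta_g}q\Bigr)\le\mu\Bigl(\max_g\beta_g+\frac2q\Bigr).
\]
It follows that $\agr(T)\ge\max_g\beta_g\ge\lambda/4-2/q\ge\eta\varepsilon/8$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Homogenization turns $T$ into a partial table $\overline T$ on $\PG(m,q)$, defined on the $k$-flats not contained in the hyperplane at infinity. The affine test is the projective test conditioned on $\ell$ not lying at infinity, an event of probability at least $1-q^{-2}$. Hence
\[
 \acc(\overline T)\ge\acc(T)-q^{-2},\qquad \agr(\overline T)\le\agr(T).
\]

Suppose that some form agrees with $\overline T$ on a set of remaining flats whose density, among all $k$-flats, is at least $d/q$. Remove all the remaining flats on which it agrees, and repeat for as long as possible. This produces forms $g_1,\dots,g_t$ and disjoint sets $B_1,\dots,B_t$, with $t\le q/d$. By Proposition~\ref{prop:global}, the partial table left at the end has acceptance probability $O(d/q)$.

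Consider any other pair $s\sim s'$ that does not lie in a common $B_i$. Up to order, $s\in B_i$ for some $i$ and $s'$ survives step $i$. Then $\overline T[s']$ and $g_i|_{s'}$ are distinct, but they agree on $s\cap s'$. In the test, $s\cap s'$ is uniform among the $\theta_k\ge q^2$ hyperplanes of $s'$. By (F1), such pairs have total probability at most $2td/q^2\le2/q$. We conclude that
\begin{equation}\label{eq:final}
 \Pr\bigl[s\sim s'\text{ and $s,s'$ lie in no common $B_i$}\bigr]\ll d/q.
\end{equation}
Dehomogenizing the $g_i$ gives \eqref{eq:list}.

Finally, let $\beta_i$ be the density of $B_i$. Since $\sum_i\beta_i\le1$, \eqref{eq:final} and Lemma~\ref{lem:expand} give
\[
 \acc(\overline T)\le\sum_i\Bigl(\beta_i^2+\frac{\beta_i}q\Bigr)+O(d/q)\le\agr(\overline T)+O(d/q).
\]
This proves \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{HKSS24}

\bibitem[AS03]{AS}
S.~Arora and M.~Sudan.
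Improved low-degree testing and its applications.
\emph{Combinatorica}, 23(3):365--426, 2003.

\bibitem[BCN89]{BCN}
A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier.
\emph{Distance-Regular Graphs}.
Springer, 1989.

\bibitem[BDL17]{BDL}
A.~Bhangale, I.~Dinur, and I.~Livni Navon.
Cube vs.\ cube low degree test.
In \emph{Innovations in Theoretical Computer Science (ITCS)}, 2017.

\bibitem[FS95]{FS}
K.~Friedl and M.~Sudan.
Some improvements to total degree tests.
In \emph{Third Israel Symposium on the Theory of Computing and Systems}, pages 190--198, 1995.

\bibitem[HKSS24]{HKSS}
P.~Harsha, M.~Kumar, R.~Saptharishi, and M.~Sudan.
An improved line-point low-degree test.
In \emph{IEEE Symposium on Foundations of Computer Science (FOCS)}, 2024.

\bibitem[LZ26]{LZ}
B.~Lund and T.~Zhang.
A combinatorial approach to point--flat incidences over finite fields.
arXiv:2609.33365, 2026.

\bibitem[MR08]{MR}
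D.~Moshkovitz and R.~Raz.
Sub-constant error low degree test of almost-linear size.
\emph{SIAM Journal on Computing}, 38(1):140--180, 2008.

\bibitem[MZ23]{MZ}
D.~Minzer and K.~Zheng.
Approaching the soundness barrier: a near optimal analysis of the cube versus cube test.
In \emph{ACM--SIAM Symposium on Discrete Algorithms (SODA)}, 2023.

\bibitem[RS97]{RS}
R.~Raz and S.~Safra.
A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP.
In \emph{ACM Symposium on Theory of Computing (STOC)}, pages 475--484, 1997.

\end{thebibliography}

\end{document}
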